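\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Proof:}]}{$\blacksquare$\end{trivlist}}

\begin{document}

\title{On the general Hodge Conjecture for threefolds fibred in abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Grothendieck's general Hodge conjecture for every smooth projective threefold with $p_g=0$ which is fibred in abelian surfaces over a curve. In fact the zero-cycles of such a threefold are supported on a surface, as the generalised Bloch conjecture predicts. We also prove the Hodge conjecture for fourfolds fibred in abelian surfaces over a surface $B$ such that $K_B+\lambda$ is not pseudo-effective, where $\lambda$ is the Hodge line bundle.
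\end{abstract}

\setcounter{section}{-1}
\section{Notation and preliminaries}

Varieties are defined over $\C$, and Chow groups have rational coefficients. For $Y$ smooth and projective we put $p_g(Y)=h^0(Y,K_Y)$. We say that $CH_0(Y)$ is \textit{supported on a divisor} if $CH_0(D)\to CH_0(Y)$ is onto for some proper closed subset $D\subset Y$. This property is a birational invariant. It holds for uniruled varieties, since every rational curve meets an ample divisor.

The \textit{general Hodge conjecture} \cite{Gro} for $Y$ asserts that every Hodge substructure of $H^k(Y,\Q)$ contained in $F^cH^k(Y,\C)$ is supported on a closed subset of codimension $c$.

\begin{prop}[Bloch--Srinivas \cite{BS}]\label{bs}
Let $Y$ be smooth and projective, with $CH_0(Y)$ supported on a divisor.
\begin{enumerate}
\item[(a)] If $\dim Y=3$, the general Hodge conjecture holds for $Y$, and homological and algebraic equivalence agree on $CH^2(Y)$.
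\item[(b)] If $\dim Y=4$, the Hodge conjecture holds for $Y$.
\end{enumerate}
\end{prop}
\begin{pf}
See \cite{BS}, Proposition 1 and Theorem 1. We recall how the first assertion follows. The Lefschetz theorems settle all degrees other than $3$. The diagonal decomposes as $Z_1+Z_2$, with $Z_1$ supported on $D'\times Y$ and $Z_2$ on $Y\times D$, for surfaces $D$ and $D'$. The image of $Z_{2*}$ is supported on $D$. On $H^3(Y,\Q)$, the map $Z_{1*}$ factors through $H^3$ of a resolution of $D'$, which is the Gysin image of $H^1$ of an ample curve. Hence the image of $Z_{1*}$ is also supported on a surface.
\end{pf}

For a smooth projective surface $S$, let $F^2CH_0(S)$ be the Albanese kernel. If $S$ is abelian or K3, its \textit{transcendental lattice} $T(S)$ is the smallest primitive sublattice of $H^2(S,\Z)$ whose complexification contains $H^{2,0}(S)$.

\begin{prop}\label{surf}
\begin{enumerate}
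\item[(a)] \textup{\cite{BKL}} If $p_g(S)=0$ and $S$ is not of general type, then $F^2CH_0(S)=0$.
\item[(b)] \textup{\cite{Kimura}} Let $A$ be an abelian surface. If $\Theta\in CH^2(A\times A)$ acts as the identity on $H^{2,0}(A)$, then it acts bijectively on $F^2CH_0(A)$.
\end{enumerate}
\end{prop}

To see (b), note that $\Theta$ is the identity on $T(A)$. The transcendental motive $t_2(A)$ of \cite{KMP} has cohomology $T(A)_\Q$ and Chow group $F^2CH_0(A)$, and it is finite-dimensional. By Kimura's nilpotence theorem, $\Theta$ induces a unipotent endomorphism of it.

Throughout, $f:Y\to B$ is a surjective morphism of smooth projective varieties whose general fibre is an abelian surface. We do not assume that $f$ has a section, and the polarisation of the fibres is arbitrary. We let $U\subset B$ be a dense open set over which $f$ is smooth, and shrink it when convenient. The \textit{Hodge line bundle} is
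$$\lambda=(f_*K_{Y/B})^{**}.$$
Its fibre at $b\in U$ is $H^{2,0}(Y_b)$.

\section{Introduction}

Let $Y$ be a threefold with $p_g(Y)=0$. The general Hodge conjecture predicts that $H^3(Y,\Q)$ is supported on a surface, and the generalised Bloch conjecture predicts the same for $CH_0(Y)$; see \cite{Vbook}. Both statements hold for uniruled threefolds. Equivariant analogues were obtained for particular families of Calabi--Yau threefolds with an involution by Bardelli \cite{Bar} and Voisin \cite{V92}.

We prove both statements for all threefolds with $p_g=0$ that are fibred in abelian surfaces (Theorem \ref{main}). Consequently they hold in Kodaira dimension one whenever the Iitaka fibre is not birational to a K3 surface (Corollary \ref{iitaka}). Our method does not reach general K3 fibrations. Over a base of any dimension we show that $CH_0(Y)$ is supported on a divisor if $K_B+\lambda$ is not pseudo-effective (Theorem \ref{neg}). For fourfolds this gives the Hodge conjecture.

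Bloch, Kas and Lieberman \cite{BKL} treat an elliptic surface by passing to its Jacobian fibration, which has the same zero-cycles and no multiple fibres. We follow their strategy, but the Jacobian no longer suffices. Section \ref{ex} gives a fibration with a section and with $p_g=0$ for which even the Kummer quotient has Kodaira dimension one. We replace each fibre instead by a K3 surface with the same transcendental lattice, chosen in a family of Weierstrass equations whose coefficients are modular forms \cite{Loo}, \cite{HU}. The resulting fibration has canonical class $K_B+\lambda$, with no correction at the singular fibres. Results of Morrison \cite{Mor} and Mukai \cite{Muk} make the isometries between the fibres algebraic, and this lets us transfer zero-cycles.

These K3 surfaces are the Shioda--Inose partners of the fibres. For principal polarisations their equations were written in terms of Siegel modular forms by Kumar \cite{Kum} and Clingher--Doran \cite{CD}, and Shioda--Inose structures in families were studied in \cite{DHNT}. The use of modular forms to control the Hodge bundle of an abelian or K3 fibration is due to Fujino \cite{Fuj}.

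\section{The K3 fibration attached to $Y$}

\subsection{The lattice $M$}

Let $E_8$ be negative definite, let $H$ be the hyperbolic plane, and put $M=H^{\oplus2}\oplus E_8$. This is the unique even unimodular lattice of signature $(2,10)$. We regard $R^2f_*\Z\oplus E_8$ as a variation of Hodge structure on $U$, with $E_8$ constant of type $(1,1)$.

\begin{lemma}\label{lattice}
The local system $R^2f_*\Z\oplus E_8$ contains a constant hyperbolic plane of type $(1,1)$. The fibres $M_b$ of its orthogonal complement are isometric to $M$ and contain $T(Y_b)$ as a primitive sublattice.
\end{lemma}
\begin{pf}
An ample class of $Y$ restricts to an invariant class $\ell\in H^2(Y_b,\Z)$, with $\ell^2=2N>0$. Write $2N-1=a_1^2+\dots+a_4^2$. In the usual coordinates of $E_8$, the vector $v=(1,a_1,\dots,a_4,0,0,0)$ is primitive and has square $-2N$. Choose $v'\in E_8$ with $v\cdot v'=1$. Then $(\ell+v)^2=0$ and $(\ell+v)\cdot v'=1$, so $\ell+v$ and $v'$ span a hyperbolic plane. It is orthogonal to $T(Y_b)$. As $H^2(Y_b,\Z)\cong H^{\oplus 3}$, its complement is even and unimodular of signature $(2,10)$.
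\end{pf}

\subsection{The surfaces $X_t$}

Let $I=\{4,10,12,16,18,22,24,28,30,36,42\}$. For $t=(t_k)_{k\in I}$ consider the equation
\begin{equation}\label{weier}
y^2=x^3+g_2(z)x+g_3(z),
\end{equation}
where
\begin{align*}
g_2&=t_4z^4+t_{10}z^3+t_{16}z^2+t_{22}z+t_{28},\\
g_3&=z^7+t_{12}z^5+t_{18}z^4+t_{24}z^3+t_{30}z^2+t_{36}z+t_{42}.
\end{align*}
Replacing $t_k$ by $t_kw^k$ makes it homogeneous of degree $42$ in $w,z,x,y$, with weights $1,6,14,21$. Let $X_t\subset\PP(1,6,14,21)$ be the corresponding surface, and put $\sigma=dz\wedge dx/y$ on the chart $w=1$.

If $X_t$ has only rational double points, its minimal resolution is an elliptic K3 surface with a section and a fibre of type $II^*$. These span a sublattice $H\oplus E_8$, whose complement is isometric to $M$. The periods of $\sigma$ thus give a point of $O(M)\backslash\Omega$, where
$$\Omega=\{\omega\in M_\C:\ \omega^2=0,\ \omega\cdot\overline\omega>0\}.$$
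By the Torelli theorem and the surjectivity of the period map, this identifies the open set of such $t$ with $O(M)\backslash\Omega$. We use this known result in the following form.

\begin{theorem}[\cite{Loo}, \cite{HU}]\label{periods}
There are holomorphic $O(M)$-invariant functions $t_k$ on $\Omega$, for $k\in I$, with $t_k(\mu\omega)=\mu^{-k}t_k(\omega)$ and with the following property. For every $\omega\in\Omega$, the minimal resolution $S$ of $X_{t(\omega)}$ is a K3 surface, and there is an isometric embedding $M\hookrightarrow H^2(S,\Z)$ taking $\omega$ to the class of $\sigma$.
\end{theorem}

The $t_k$ have no common zero, because $X_0$ is rational.

Let $\omega$ be a local generator of $\lambda$ on $U$. By Lemma \ref{lattice} its values lie in $\Omega$, up to the action of $O(M)$. The expression
$$\theta_k=t_k(\omega)\,\omega^{\otimes k}$$
is independent of $\omega$, and defines a holomorphic section of $\lambda^{k}$ over $U$.

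\subsection{$\theta_k$ extends to $B$}

\begin{prop}\label{extend}
Each $\theta_k$ extends to an element of $H^0(B,\lambda^k)$. These sections are not all zero.
\end{prop}
\begin{pf}
The second assertion has just been observed. For the first, by Hartogs' theorem and GAGA it suffices to extend $\theta_k$ across the general points of the divisors in $B\setminus U$. At such a point $f_*K_{Y/B}$ is invertible. Take a small polydisc with coordinates $(s,u)$ in which $B\setminus U$ is $\{s=0\}$. A holomorphic form of top degree extends across a divisor if and only if it is locally square integrable. So a section $\omega$ of $\lambda$ over $s\ne0$ extends if and only if, locally,
\begin{equation}\label{ltwo}
\int\|\omega\|^2\,|ds\wedge du|^2<\infty,\qquad\mbox{where }\ \|\omega\|^2=\int_{Y_b}\omega\wedge\overline\omega .
\end{equation}

Put $s=\tau^m$, with $m$ chosen so that the monodromy becomes unipotent. Choose a symplectic basis of $H_1(Y_b,\Q)$ whose first two vectors are invariant and span a Lagrangian. Let $(1,Z)$ be the normalised period matrix, and let $\omega_Z$ be the wedge product of the two normalised one-forms. It is single-valued for $\tau\ne0$. By the nilpotent orbit theorem \cite{Sch},
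$$Z=\frac{\log\tau}{2\pi i}\,Q+Z_0(\tau,u),$$
with $Q$ real and positive semidefinite and $Z_0$ holomorphic. Moreover $\mathrm{Im}\,Z\geq\varepsilon\cdot 1$ near $\tau=0$, for some $\varepsilon>0$. Since $\|\omega_Z\|^2$ is a constant multiple of $\det\mathrm{Im}\,Z$, there are positive constants with
\begin{equation}\label{norm}
c\leq\|\omega_Z\|^2\leq c'(\log|\tau|)^2.
\end{equation}

The function $F_k(Z)=t_k(\omega_Z)$ is defined and holomorphic on the whole Siegel upper half space of degree $2$. The stabiliser of $H_1(Y_b,\Z)$ in $Sp_4(\Q)$ fixes $\ell$, so it acts on $M_b$ by isometries. Hence $F_k$ is a Siegel modular form of weight $k$ for this arithmetic group. By Koecher's principle it is bounded on $\mathrm{Im}\,Z\geq\varepsilon\cdot1$.

Now let $\omega$ generate $\lambda$ on the polydisc, and write $\omega=\varphi\,\omega_Z$. The function $\varphi$ has no zeros for $\tau\neq0$. By (\ref{ltwo}) and (\ref{norm}), $\tau^{m-1}\varphi$ is square integrable, hence holomorphic. So $\varphi$ is $\tau^{-a}$ times a unit, for some integer $a$. If $a$ were negative, $\omega/s$ would also satisfy (\ref{ltwo}), because $|\tau|^{-2a-2}(\log|\tau|)^2$ would be integrable. This is impossible for a generator. Therefore $a\geq0$, and $t_k(\omega)=\varphi^{-k}F_k(Z)$ is bounded. It extends by Riemann's theorem.
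\end{pf}

\subsection{The fibration $\X\to B$}

Let $W\subset B$ be an open set on which $\lambda$ has a generator $\omega$. Write $\theta_k=t_k\omega^{\otimes k}$. The homogeneous form of (\ref{weier}) then defines a hypersurface in $W\times\PP(1,6,14,21)$. For another generator $\omega'=\mu\omega$ we have $t_k'=\mu^{-k}t_k$, and the substitution $w'=\mu w$ identifies the two hypersurfaces. By gluing we obtain a flat projective morphism with irreducible fibres
$$\pi:\X\longrightarrow B.$$
Under the substitution, $\sigma'=\mu^{21-6-14}\sigma=\mu\sigma$. So the rule $\omega\mapsto\sigma$ does not depend on the generator.

\begin{lemma}\label{canon}
Let $\X^\circ\subset\X$ be the open set where $\pi$ is smooth. Then $\X\setminus\X^\circ$ is finite over $B$, and $K_{\X^\circ}=\pi^*(K_B+\lambda)$.
\end{lemma}
\begin{pf}
For every $t$, including $t=0$, the polynomial $4g_2^3+27g_3^2=27z^{14}+\cdots$ is nonzero. So $X_t$ has finitely many singular points with $w\neq0$. Along the curve $w=0$, $y^2=x^3+z^7$, the punctured affine cone over $X_t$ is smooth. Thus $X_t$ can be singular there only at the three points where $xyz=0$. This proves the first assertion. Since $1+6+14+21=42$, adjunction shows that $\sigma$ generates the relative canonical bundle on $\X^\circ$. Hence $\omega\mapsto\sigma$ is an isomorphism $\pi^*\lambda\cong K_{\X^\circ/B}$.
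\end{pf}

We fix a projective resolution $\tX\to\X$ which is an isomorphism over $\X^\circ$, and shrink $U$ so that $\tX$ is smooth over it. For $b\in U$, the fibre $\tX_b$ is birational to the K3 surface $S_b$ which resolves $\X_b$.

\section{Zero-cycles on $Y$}

\subsection{From $\tX$ to $Y$}

\begin{lemma}\label{fibre}
For $b\in U$ there are cycles $\Gamma_b\in CH^2(Y_b\times\tX_b)$ and $\Gamma_b'\in CH^2(\tX_b\times Y_b)$ such that $\Gamma_{b*}\omega=\sigma$ and $\Gamma'_{b*}\sigma=\omega$.
\end{lemma}
\begin{pf}
We may replace $\tX_b$ by $S=S_b$. Put $A=Y_b$. Lemma \ref{lattice} and Theorem \ref{periods} give an integral Hodge isometry $\iota:T(A)\to T(S)$ with $\iota(\omega)=\sigma$. By \cite{Mor}, Theorem 6.3, $S$ has a Shioda--Inose structure. That is, there is a rational map $r$ of degree two from $S$ to a Kummer surface $S'$ such that $r_*:T(S)(2)\to T(S')$ is a Hodge isometry. Here $(2)$ means that the form is doubled. The Kummer map $q$ of $A$ likewise gives a Hodge isometry $q_*:T(A)(2)\to T(Km\,A)$. The inverses of $r_*$ and $q_*$ are induced by the algebraic correspondences $\frac12r^*$ and $\frac12q^*$.

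The composite $r_*\,\iota\,(q_*)^{-1}$ is a Hodge isometry between the transcendental lattices of two K3 surfaces of Picard number at least $17$. By Mukai's theorem \cite{Muk}, which holds for Picard number at least $11$, this isometry and its inverse are induced by algebraic cycles. The same is then true of $\iota$ and $\iota^{-1}$.
\end{pf}

\begin{prop}\label{transfer}
If $CH_0(\tX)$ is supported on a divisor, then so is $CH_0(Y)$.
\end{prop}
\begin{pf}
We first spread out the cycles of Lemma \ref{fibre}. Cycles with rational coefficients on the fibres of $Y_U\times_U\tX_U\to U$ are parametrised by countably many smooth varieties over $U$. On each of these the universal cycle induces an algebraic homomorphism between the bundles of two-forms. So the condition that it send $\omega$ to $\sigma$ is Zariski closed. By Lemma \ref{fibre} the images of these closed subsets cover $U$, and hence one of them dominates $U$.

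After shrinking $U$ we obtain a family of such cycles over a finite \'etale cover of $U$. Push it forward and divide by the degree of the cover. Since the rule $\omega\mapsto\sigma$ is defined on $U$ itself, the result is a cycle $\Gamma\in CH^2(Y_U\times_U\tX_U)$ with $\Gamma_{b*}\omega=\sigma$ for all $b\in U$. We construct $\Gamma'$ in the same way, and let $\overline{\Gamma}'$ be its closure in $\tX\times Y$.

For $b\in U$ the correspondence $\Gamma'_b\circ\Gamma_b$ is the identity on $H^{2,0}(Y_b)$. Proposition \ref{surf}(b) gives
$$F^2CH_0(Y_b)\subset\Gamma'_{b*}CH_0(\tX_b).$$
Let $\Sigma\subset Y$ be a general very ample divisor, and shrink $U$ so that the curves $\Sigma_b$ are smooth. The Jacobian of $\Sigma_b$ maps onto the Albanese variety of $Y_b$. Hence $CH_0(Y_b)$ is spanned by $F^2CH_0(Y_b)$ and the points of $\Sigma_b$. Every zero-cycle of $Y$ can be moved into $Y_U$, so
\begin{equation}\label{span}
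CH_0(Y)=\overline{\Gamma}'_*CH_0(\tX)+\mathrm{Im}\,CH_0(\Sigma).
\end{equation}

Let $d=\dim Y=\dim\tX$. By hypothesis there is a smooth projective $D$ of pure dimension $d-1$ and a morphism $j:D\to\tX$ which is onto on $CH_0$. The correspondence $\overline{\Gamma}'\circ j$ is represented by a cycle of dimension $d-1$ on $D\times Y$. Its support projects to a proper closed subset of $Y$, which supports the first summand of (\ref{span}).
\end{pf}

\subsection{The case $K_B+\lambda$ not pseudo-effective}

\begin{theorem}\label{neg}
Let $f:Y\to B$ be a fibration in abelian surfaces such that $K_B+\lambda$ is not pseudo-effective. Then $CH_0(Y)$ is supported on a divisor. In particular, if $\dim Y=4$, the Hodge conjecture holds for $Y$.
\end{theorem}
\begin{pf}
By Propositions \ref{transfer} and \ref{bs} it suffices to show that $\tX$ is uniruled. Let $P\in\X^\circ$ be a general point. By \cite{BDPP}, Theorem 0.2, there is an irreducible curve $C\subset B$ through $\pi(P)$ with $(K_B+\lambda)\cdot C<0$. By Lemma \ref{canon}, the irreducible threefold $\pi^{-1}(C)$ meets $\X\setminus\X^\circ$ in dimension at most one.

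Cut this threefold by two general hypersurfaces of large degree through $P$. We get a complete irreducible curve $C'\subset\X^\circ$ through $P$. It maps onto $C$, because it meets every fibre over $C$. Lemma \ref{canon} now gives $K_{\tX}\cdot C'<0$. Such a curve passes through a general point, so $\tX$ is uniruled by the theorem of Miyaoka and Mori \cite{MM}.
\end{pf}

\subsection{The general Hodge Conjecture for $\dim Y=3$, $p_g(Y)=0$}

\begin{theorem}\label{main}
Let $Y$ be a smooth projective threefold with $p_g(Y)=0$. Suppose that $Y$ has a morphism onto a smooth curve whose general fibre is an abelian surface. Then $CH_0(Y)$ is supported on a surface, the general Hodge conjecture holds for $Y$, and homological and algebraic equivalence agree on $CH^2(Y)$.
\end{theorem}
\begin{pf}
By Proposition \ref{bs} only the first assertion needs proof. Let $B$ be the curve and $g$ its genus. The sheaf $f_*K_{Y/B}$ is invertible, so
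$$h^0(B,K_B+\lambda)=p_g(Y)=0.$$
Proposition \ref{extend} gives $\deg\lambda\geq0$, and Riemann--Roch gives $g-1+\deg\lambda\leq0$. There are two cases.

\begin{enumerate}
\item[(a)] $g=0$ and $\deg\lambda\leq1$. Then $\deg(K_B+\lambda)<0$, and Theorem \ref{neg} applies.

\item[(b)] $g=1$ and $\lambda$ is nontrivial of degree $0$. By Proposition \ref{extend}, $\lambda$ has finite order $n>1$. Let $B'\to B$ be the associated \'etale cover. Its group $G\cong\Z/n$ acts on $B'$ by translations, and acts on a global generator $\omega$ of $\lambda_{B'}$ through a faithful character. The functions $t_k(\omega)$ are regular on $B'$, hence constant. So $\X\times_BB'=X_t\times B'$, with $G$ acting diagonally. On $X_t$ it multiplies $w$, and therefore $\sigma$, by a faithful character.

Let $S$ be the K3 surface resolving $X_t$. Then $\tX$ is birational to the smooth threefold $(S\times B')/G$. Write $[P,b]$ for the class in $CH_0$ of the image of $(P,b)$ in this threefold. For $\gamma\in G$ the points $b$ and $\gamma b$ differ by torsion, so they have the same class in $CH_0(B')$. Thus $[P,b]=[\gamma P,\gamma b]=[\gamma P,b]$, and
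$$[P,b]=\frac1n\sum_{\gamma\in G}[\gamma P,b].$$
A resolution of $S/G$ has no holomorphic forms of positive degree, and is dominated by $S$. By Proposition \ref{surf}(a) its group $CH_0$ is $\Q$. Hence the class of $\sum_\gamma\gamma P$ in $CH_0(S)$ does not depend on $P$, and neither does $[P,b]$. So the zero-cycles of $(S\times B')/G$ are supported on a curve, and Proposition \ref{transfer} applies.
\end{enumerate}
\end{pf}

\begin{remark}
{\rm When $B=\PP^1$ and $\deg\lambda=1$, the $\theta_k$ are binary forms of degree $k$. Then $\X$ is birational to a hypersurface of degree $42$ in $\PP(1,1,6,14,21)$, which is a possibly very singular member of a family of Fano threefolds. It plays the part that the rational elliptic surface plays in \cite{BKL}.}
\end{remark}

\begin{corollary}\label{iitaka}
Let $Y$ be a smooth projective threefold of Kodaira dimension one with $p_g(Y)=0$. If the general fibre of its Iitaka fibration is not birational to a K3 surface, the conclusions of Theorem \ref{main} hold for $Y$.
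\end{corollary}
\begin{pf}
It suffices to prove the assertion on $CH_0$, which is birationally invariant. So we may assume that the Iitaka fibration is a morphism with minimal generic fibre. If the fibres are abelian, Theorem \ref{main} applies. Otherwise they are Enriques or bielliptic, and their Albanese kernels vanish by Proposition \ref{surf}(a). The argument leading to (\ref{span}) then shows that $CH_0(Y)$ is supported on an ample divisor.
\end{pf}

\section{An example with non-uniruled Kummer quotient}\label{ex}

We show that Theorem \ref{main} cannot be reduced to the uniruled case by passing to the Jacobian or to the Kummer fibration. Let $p,a,b\in\C[s]$ be general cubics and let $l\in\C[s]$ be general of degree one. Consider the elliptic surfaces over $\PP^1$
$$E_1:\ y_1^2=x_1^3+pl\,x_1+p^2,\qquad E_2:\ y_2^2=x_2^3+p^3a\,x_2+p^5b.$$
At the roots of $p$ their fibres have types $III$ and $III^*$ respectively. Their other singular fibres are nodal and lie over distinct finite points. Let $Y$ be a resolution of $E_1\times_{\PP^1}E_2$. It is fibred in abelian surfaces and has a section.

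\begin{prop}
One has $p_g(Y)=0$, and both $Y$ and $Y/\pm1$ have Kodaira dimension one.
\end{prop}
\begin{pf}
The form $\omega=(dx_1/y_1)\wedge(dx_2/y_2)$ generates $\lambda$ at the finite points where $p\neq0$. It vanishes to order $1+3$ at infinity. Near a root $s_0$ of $p$ put $s-s_0=\tau^4=u^2$, with $u=\tau^2$, and
$$(x_1,y_1,x_2,y_2)=(\tau^2\xi_1,\ \tau^3\eta_1,\ \tau^6\xi_2,\ \tau^9\eta_2).$$
The new equations define a smooth family $\mathcal A$ of abelian surfaces over the $u$-disc. On it $\omega'=\tau^4\omega$ is a nowhere vanishing relative form. By (\ref{ltwo}), $p\omega$ generates $\lambda$ at $s_0$. Hence $\deg\lambda=4-3=1$ and $p_g(Y)=0$.

Near $s_0$, the quotient $Y/\pm1$ is bimeromorphic to the quotient of $\mathcal A$ by the automorphism of order four
$$\gamma:(u,\xi_1,\eta_1,\xi_2,\eta_2)\longmapsto(-u,-\xi_1,i\eta_1,-\xi_2,-i\eta_2).$$
At their fixed points, $\gamma^{\pm1}$ have eigenvalues $(-1,i,-i)$ and $\gamma^2$ has eigenvalues $(1,-1,-1)$. By the Reid--Tai criterion this quotient has canonical singularities. The same holds for $Y/\pm1$ away from the roots of $p$, where the involution preserves a local volume form.

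For $h\in\C[s]$ of degree at most two, consider the form
$$h\,p^{-2}\,(p\omega\wedge ds)^{\otimes4}.$$
It is invariant under $\pm1$, and regular away from the roots of $p$, including over infinity. On $\mathcal A$ it is a holomorphic multiple of $(\omega'\wedge du)^{\otimes4}$. So it is regular on a resolution of $Y/\pm1$, whose fourth plurigenus is therefore at least three. Both Kodaira dimensions are thus at least one. They are at most one because the fibres over $\PP^1$ have Kodaira dimension zero.
\end{pf}

\end{document}
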